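\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{natbib}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\out}{\mathsf{Out}(\mathbb{F})}
\newcommand{\aut}{\mathsf{Aut}(\mathbb{F})}
\newcommand{\cH}{\mathcal{H}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Theorem \ref{ELT}}
\newtheorem*{introB}{Theorem \ref{rank}}
\newtheorem*{introC}{Theorem \ref{groups}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[An ending lamination theorem for free groups]{An ending lamination theorem for hyperbolic extensions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\F$ be a free group of rank $N\geq 3$. A ray in $\out$ whose bundle of Cayley trees is Gromov hyperbolic has an ending lamination. We prove that the lamination determines the bundle up to equivariant quasi-isometry if and only if the ray does not spend arbitrarily long times near stabilizers of free splittings with at least two nontrivial vertex groups. No irreducibility is assumed.

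It follows that the analogue for $\F$ of the bounded geometry ending lamination theorem is true exactly when $N\leq 5$. We also show, in every rank, that a non-elementary subgroup of $\out$ with hyperbolic extension is determined up to commensurability by its ending lamination set.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a free group of finite rank $N\geq 3$. The preimage in $\aut$ of a subgroup $\cH<\out$ is an extension
$$1\rightarrow \F\rightarrow G_\cH\rightarrow \cH\rightarrow 1 .$$
If $G_\cH$ is hyperbolic, the inclusion of $\F$ extends to a Cannon--Thurston map $\partial\F\to\partial G_\cH$ \citep{Mj-98}. The pairs of points that it identifies form the \textit{ending lamination set} $\Lambda_\cH$, which is a union of laminations $\Lambda_z$ indexed by $z\in\partial\cH$ \citep{Mj-97}. These laminations were described by \cite{KL-15} for a fully irreducible automorphism, by \cite{Gh-20} for an arbitrary hyperbolic automorphism, and by \cite{DKT-16} for convex cocompact $\cH$. In general $\partial\F/\Lambda_z$ is a dendrite \citep{Fi-20} and the Cannon--Thurston map is uniformly finite-to-one \citep{BHLM-26}.

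All of these results pass from the geometry to the lamination. For surface groups the main theorem goes in the other direction: the ending laminations determine the geometry. This was proved by \cite{Mi-94} for manifolds of bounded geometry and by \cite{BCM-12} in general; see \cite{Mj-18} for a survey. The bounded geometry case has a coarse form, due to \cite{Mo-03} and \cite{Bo-13}: a Gromov hyperbolic bundle of hyperbolic planes over a cobounded path in Teichm\"uller space is determined up to equivariant quasi-isometry by its ending laminations. We determine exactly when the corresponding statement holds for $\F$.

A \textit{ray} is a sequence $\gamma=(\phi_t)_{t\geq0}$ in $\out$ with steps of bounded length. Each $\phi_t$ gives a Cayley tree of $\F$, and these trees form a bundle $X_\gamma$ over $[0,\infty)$. We call $\gamma$ \textit{hyperbolic} if $X_\gamma$ is Gromov hyperbolic. Its \textit{ending lamination} $\Lambda(\gamma)$ is then the set of pairs identified by the Cannon--Thurston map $\partial\F\to\partial X_\gamma$. A geodesic ray to $z$ in a group $\cH$ as above is an example, with $\Lambda(\gamma)=\Lambda_z$. We say that $\gamma$ is \textit{rigid} if $X_{\gamma'}$ is $\F$-equivariantly quasi-isometric to $X_\gamma$ for every hyperbolic ray $\gamma'$ with $\Lambda(\gamma')=\Lambda(\gamma)$.

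Rigidity can fail. If $\Phi_A$ and $\Phi_B$ are hyperbolic automorphisms of the factors of $\F=A*B$, then the rays generated by $\Phi_A*\Phi_B$ and by $\Phi_A^2*\Phi_B$ have the same lamination (Remark \ref{examples}). The lamination does not record the relative speed of the two factors. Call a free splitting a \textit{product splitting} if it has at least two orbits of vertices with nontrivial stabilizer. We say that $\gamma$ \textit{lingers in product regions} if it has arbitrarily long subpaths within a fixed distance of left cosets of the stabilizer of some product splitting (Definition \ref{linger}). In Section \ref{main} we show that this is the only obstruction to rigidity, and that it is always an obstruction.

\begin{introA}
A hyperbolic ray $\gamma$ in $\out$ is rigid if and only if it does not linger in product regions. If it lingers, then there are continuum many hyperbolic rays with ending lamination $\Lambda(\gamma)$ no two of which have equivariantly quasi-isometric bundles.
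\end{introA}

The closest earlier results concern convex cocompact groups. There \cite{DKT-16} identify $\Lambda_z$ with the dual lamination of an arational tree, and it follows from the stability theorem of \cite{DT-18} that two rays of this kind with the same lamination fellow travel. That argument needs both rays to make linear progress in the free factor graph. A general hyperbolic ray can have bounded image in that graph, and even in the free splitting graph, and we use neither.

Instead we compare the two ways in which the rays measure length along their common leaves. A connectivity property of ending laminations (Lemma \ref{conn}) shows that these measurements determine the trees. If the rays separate, a counting argument lets us color the lamination of a limit of $\gamma$ with two colors that change at only finitely many orbits of places (Proposition \ref{color}). From such a coloring we construct a product splitting which the limit coarsely preserves (Proposition \ref{split}).

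Section \ref{appl} contains two applications. A hyperbolic ray can only linger near a splitting whose nontrivial vertex groups have rank at least three, and this gives a sharp threshold.

\begin{introB}
Every hyperbolic ray in $\out$ is rigid if and only if $N\leq5$.
\end{introB}

For $N\geq 6$ non-rigid rays occur inside hyperbolic extensions, and they can converge to the boundary of the free factor graph (Remark \ref{examples}). Even so, the ending laminations of a non-elementary group, taken together, always determine the group.

\begin{introC}
Let $\cH,\cH'<\out$ be non-elementary subgroups with hyperbolic extensions. The following are equivalent:
\begin{enumerate}
\item $\Lambda_\cH=\Lambda_{\cH'}$.
\item There is an $\F$-equivariant homeomorphism $\partial G_\cH\to\partial G_{\cH'}$.
\item $\cH\cap\cH'$ has finite index in $\cH$ and in $\cH'$.
\end{enumerate}
Moreover $\cH$ has finite index in the stabilizer of $\Lambda_\cH$ in $\out$.
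\end{introC}

The last assertion is a counterpart of the theorem of \cite{BFH-97} that the attracting lamination of a fully irreducible automorphism has virtually cyclic stabilizer.

\section{Preliminaries}

This section fixes notation and collects the consequences of flaring that we need. The methods are those of \cite{BF-92}, \cite{Mj-trees} and \cite{MS-12}. We give proofs because our rays need not come from a group.

\subsection{Trees and lines}
Fix a basis of $\F$, with Cayley tree $T$, and a left-invariant word metric on $\out$. For $\Phi\in\aut$ let $\Phi T$ be the Cayley tree of the image basis. Up to equivariant isometry it depends only on the outer class of $\Phi$. All these trees have vertex set $\F$ and boundary $\partial\F$. Two outer automorphisms are a bounded distance apart if and only if their trees are equivariantly quasi-isometric with bounded constants. Two such quasi-isometries between the same trees are boundedly close, since they agree on $\partial\F$.

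A \textit{line} is an unordered pair of distinct points of $\partial\F$, called its \textit{ends}. We do not pass to the quotient by $\F$, and we identify a line with its realization in whichever tree is under discussion. Given lines $\ell$ and $m$, a vertex of $\ell$ is \textit{interior to $\ell\cap m$} if both edges of $\ell$ at this vertex lie in $m$. If the nearest point projection of a vertex to $\ell$ is interior to $\ell\cap m$, then it is also the projection of that vertex to $m$.

\subsection{Rays, sections and flaring}\label{sec:flare}
Given a ray $\gamma=(\phi_t)$, choose lifts $\Phi_t\in\aut$ such that the steps $\Phi_t^{-1}\Phi_{t+1}$ lie in a finite set. Let $T_t=\Phi_tT$, with metric $d_t$ and translation length $\|\cdot\|_t$. The graph $X_\gamma$ is the disjoint union of the $T_t$ together with an edge from $g\in T_t$ to $g\in T_{t+1}$ for all $g$ and $t$. Other lifts give an equivariantly quasi-isometric graph.

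Let $p^\ell_t$ be the projection to a line $\ell$ in $T_t$, and put
$$d^\ell_t(a,b)=d_t(p^\ell_ta,\,p^\ell_tb).$$
This is the length of $[a,b]\cap\ell$ in $T_t$.

A \textit{$\kappa$-section} is a sequence $x_t\in\F$ with $d_t(x_t,x_{t+1})\leq\kappa$. Constant sequences are sections. By stability of quasigeodesics, projecting a section at each time to the geodesic between two fixed points of $\F\cup\partial\F$ gives a section with a larger constant. So does projecting a boundary point other than these two. We write $p^\ell a$, $p^\ell p^m a$ and so on for the resulting sections. Stability also gives:
\begin{itemize}
\item[(S)] Two $\kappa$-sections on a line which are far enough apart at time $t$, in terms of $\kappa$, lie in the same order along the line at times $t\pm1$.
\end{itemize}
Unless stated otherwise, $\kappa$ is fixed and large enough to allow three successive projections. There is $K\geq 1$ such that the distance $f(t)=d_t(x_t,y_t)$ between two sections satisfies
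\begin{equation}\label{lip}
f(t\pm1)+1\leq K(f(t)+1).
\end{equation}

\begin{lemma}\label{flare}
The following are equivalent for a ray $\gamma$.
\begin{enumerate}
\item $\gamma$ is hyperbolic.
\item For each $\kappa$ there are $C\geq1$ and $\lambda>1$ such that the distance between any two $\kappa$-sections satisfies
\begin{equation}\label{convex}
f(t)\leq C\big(1+\lambda^{r-t}f(r)+\lambda^{t-s}f(s)\big)\qquad (r\leq t\leq s).
\end{equation}
\item There are $C$ and $\lambda>1$ with $\|g\|_t\leq C(\lambda^{r-t}\|g\|_r+\lambda^{t-s}\|g\|_s)$ for all $g\in\F$ and $r\leq t\leq s$.
\item There is $n$ with $\max(\|g\|_{t-n},\|g\|_{t+n})\geq2\|g\|_t$ for all $g\in\F$ and $t\geq n$.
\end{enumerate}
Given the set of steps, the constants in (2), (3) and (4) control one another.
\end{lemma}

\begin{proof}
By \cite{BF-92} and \cite[Theorem 4.3 and Proposition 5.8]{MS-12}, $X_\gamma$ is hyperbolic if and only if it flares: for each $\kappa$ there are $n$ and $\mu>1$ such that $\max(f(t-n),f(t+n))\geq\mu f(t)$ whenever $t\geq n$ and $f(t)$ exceeds a uniform threshold. Once $f$ has grown in one direction it must continue to do so. Hence flaring and \eqref{lip} give (2), and clearly (2) implies flaring. To get (3), apply (2) to the constant sections $1$ and $g^k$, divide by $k$ and let $k\to\infty$. Clearly (3) implies (4).

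Assume (4), which is the conjugacy flaring of \cite{DT-18}. Adding at most one letter makes a reduced word cyclically reduced. So, given two sections and a time $t$, there is $g$ with $d_t(gx_t,y_t)\leq1$ and $\|g\|_t\geq f(t)$. Then $f(t\pm n)\geq\|g\|_{t\pm n}-B$ with $B$ depending only on $n$, $\kappa$ and the steps, and flaring follows.
\end{proof}

We call the set of steps and the constants of Lemma \ref{flare} the \textit{constants of $\gamma$}. The \textit{shift} of $\gamma$ by $t$ has lifts $(\Phi_t^{-1}\Phi_{t+u})_u$. Any sequence of shifts by times $t_k\to\infty$ has a subsequence which converges, meaning that each coordinate is eventually constant. The result is a \textit{limit ray} of $\gamma$ if we use $u\geq0$, and a \textit{two-sided limit} if we use $u\in\mathbb Z$. Limits of a hyperbolic ray satisfy (2)--(4) with the same constants. In particular its limit rays are hyperbolic.

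\begin{lemma}\label{qg}
Along a hyperbolic ray, the times at which a nontrivial element has translation length at most $D$ lie in an interval whose length is bounded in terms of $D$. A hyperbolic ray is a quasigeodesic in $\out$. Two hyperbolic rays have equivariantly quasi-isometric bundles if and only if they are at finite Hausdorff distance.
\end{lemma}

\begin{proof}
Lemma \ref{flare}(3), applied at the midpoint of $[r,s]$, shows that $\|g\|_r+\|g\|_s$ is at least exponential in $s-r$ when $g\neq1$. This gives the first claim. Taking for $g$ a basis element of $T_r$ gives the second.

If $\gamma$ and $\gamma'$ are at finite Hausdorff distance, there is a quasi-isometry $h$ of $[0,\infty)$ and there are uniform equivariant quasi-isometries $T_t\to T'_{h(t)}$. These commute with the passage between fibers up to bounded error, so they define an equivariant quasi-isometry of the bundles. Conversely, such a map sends $1\in T_t$ to a point of some $T'_s$ which the basis of $T_t$ moves a bounded amount. Then $\phi_t$ is close to $\phi'_s$.
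\end{proof}

\subsection{Ending laminations}
Let $\gamma$ be hyperbolic. By \cite{Mj-trees} the inclusion $T_0\to X_\gamma$ extends continuously to an equivariant map $\partial\F\to\partial X_\gamma$. Its nonempty fibers are called \textit{classes}. A \textit{leaf} is a line whose ends lie in one class, and $\Lambda(\gamma)$ is the closed, $\F$-invariant set of all leaves. Rays with equivariantly quasi-isometric bundles have the same leaves.

\begin{lemma}\label{leaf}
The following are equivalent for a line $\ell$.
\begin{enumerate}
\item $\ell$ is a leaf.
\item Any two sections on $\ell$ stay a bounded distance apart.
\item $\liminf_t d^\ell_t(a,b)<\infty$ for all $a,b\in\F$.
\item $\liminf_t d^\ell_t(a,b)<\infty$ for all $a,b\in\partial\F$ that are not ends of $\ell$.
\end{enumerate}
Moreover $\Lambda(\gamma)$ is nonempty.
\end{lemma}

\begin{proof}
Sections are uniform quasigeodesic rays in $X_\gamma$. Let $a_n,b_n$ be vertices of $\ell$ in $T_0$ tending to its two ends.

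The maps $p^\ell_t$ form a coarsely Lipschitz retraction of $X_\gamma$ onto the union of the realizations of $\ell$, which is Mitra's ladder. So the ladder is quasiconvex, and the geodesic from $a_n$ to $b_n$ in $X_\gamma$ is close to a coarse path in the ladder. By (S), for large $n$ this path comes uniformly close to any given section on $\ell$. If (2) fails, two such sections converge to different points of $\partial X_\gamma$. The geodesics then meet a fixed compact set, so $\ell$ is not a leaf. Thus (1) implies (2), which implies (3) and (4).

Assume (3) or (4). By \eqref{convex} the sections $p^\ell a$ in question are pairwise at bounded distance, so they converge to one point $\zeta\in\partial X_\gamma$. One of them starts at each $a_n$ and each $b_n$, and these sections leave every compact set as $n\to\infty$. Hence $a_n\to\zeta$ and $b_n\to\zeta$, which is (1).

Finally let $a_n,b_n$ be adjacent in $T_n$. Then $d_0(a_n,b_n)\to\infty$ by Lemma \ref{qg}. After translating and passing to a subsequence, the segments $[a_n,b_n]$ converge to a line $\ell$. Apply \eqref{convex} on $[0,n]$ to the projections of $a,b\in\F$ to $[a_n,b_n]$. In the limit $d^\ell_t(a,b)\leq C(2+d_0(a,b))$ for all $t$, so $\ell$ is a leaf.
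\end{proof}

It follows that the shift of $\gamma$ by $t$ has lamination $\Phi_t^{-1}\Lambda(\gamma)$, and that every vertex of every $T_t$ lies on a leaf. Letting $s\to\infty$ in \eqref{convex}, we see that two sections on a leaf satisfy
\begin{equation}\label{contract}
f(t)\leq C\big(1+\lambda^{r-t}f(r)\big)\qquad(r\leq t).
\end{equation}

\begin{lemma}\label{closure}
Let $\gamma_k\to\gamma$ be hyperbolic rays with common constants; we allow $\gamma_k=\gamma$. Let $n_k\to\infty$ and let $\ell_k\to\ell$ be lines. Suppose that in the $n_k$-th tree of $\gamma_k$ the line $\ell_k$ is covered by two leaves of $\Lambda(\gamma_k)$ and a segment of uniformly bounded length. Then $\ell\in\Lambda(\gamma)$.

In particular, two leaves of $\Lambda(\gamma)$ whose distance in $T_t$ stays bounded have all their ends in one class.
\end{lemma}

\begin{proof}
Fix $a,b\in\F$. By \eqref{contract} the numbers $d^{\ell_k}_{n_k}(a,b)$, computed in $\gamma_k$, are bounded. By \eqref{convex} so are the $d^{\ell_k}_t(a,b)$ for $t\leq n_k$. Hence $d^\ell_t(a,b)$ is bounded. For the last sentence, take $\ell_k=\ell$ to join an end of one leaf to an end of the other.
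\end{proof}

\begin{lemma}\label{order}
There is an integer $M>C+1$, depending only on the constants of $\gamma$, such that the following hold for every leaf $\ell$.
\begin{enumerate}
\item Two sections on $\ell$ that are at least $M$ apart at time $t$ lie in the same order, and at least $\lambda^{t-r}$ apart, at every time $r\leq t$.
\item Let $x$ be a section on $\ell$. If a line $m$ contains the $M$-neighborhood of $x_t$ in $\ell\subset T_t$, then it contains the $\lambda^t$-neighborhood of $x_0$ in $\ell\subset T_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), inequality \eqref{contract} gives $f(r)\geq\lambda^{t-r}(M-C)/C$, so (S) applies at each step if $M$ is large. For (2), let $u,v$ be the endpoints of the neighborhood in $T_t$. By (1), at time $0$ the sections $p^\ell p^mu$ and $p^\ell p^mv$ lie on opposite sides of $x_0$, at distance at least $\lambda^t$ from it. So the projection of $m$ to $\ell$ is not a single point, and it therefore equals $\ell\cap m$.
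\end{proof}

The finiteness of classes in the next lemma is known \citep{BHLM-26}. We also need the count of orbits.

\begin{lemma}\label{finite}
Classes with more than one point are finite and have trivial stabilizer in $\F$. There are finitely many orbits of classes with more than two points.
\end{lemma}

\begin{proof}
The axis $\ell$ of $g\neq1$ has $d^\ell_t(1,g^k)\geq k$ for all $t$ and $k$, so by \eqref{contract} it is not a leaf. A closed $g$-invariant set with at least two points contains both ends of this axis. Hence the stabilizers are trivial.

It remains to show that there are finitely many orbits of \textit{tripods}, that is, triples of distinct points of one class. The centers of a tripod in the trees $T_t$ form a section on each of its three leaves. Up to translation there are at most $n$ possibilities for the part of a tripod within distance $M$ of its center in $T_t$, where $n$ does not depend on $t$. Given $n+1$ tripods and a time $t$, two of them therefore have translates which agree on this part. By Lemma \ref{order}(2), in $T_0$ these translates agree within distance $\lambda^t$ of a common center. Some pair occurs for infinitely many $t$, and these two tripods lie in one orbit.
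\end{proof}

\subsection{Free splittings and walls}\label{sec:walls}
A \textit{free splitting} is a minimal simplicial $\F$-tree $S$, not a point, with trivial edge stabilizers and no vertices of valence two. We consider splittings up to equivariant isomorphism. There are at most $3N-3$ orbits of edges. A \textit{blow-up} of $S$ is a free $\F$-tree obtained by replacing each vertex $v$ with a Cayley tree of its stabilizer, the \textit{vertex space} of $v$, and attaching the edges of $S$ equivariantly at vertices of these spaces.

A \textit{wall} is a partition of $\partial\F$ into two nonempty clopen sets, its \textit{sides}. A line \textit{crosses} the wall, or either of its sides, if it has one end in each side. The lines crossing a wall form a compact set. Two walls are \textit{nested} if a side of one is disjoint from a side of the other. Each edge of $S$ cuts a blow-up in two and so defines a wall. By the tree construction of \cite{Du-79}, this gives a bijection between free splittings and nonempty $\F$-invariant families of pairwise nested walls with finitely many orbits. We let $\out$ act on splittings through its action on such families.

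Suppose that for each wall of $S$ and each $t$ there is a ball in $T_t$, of radius independent of $t$, which meets every line crossing the wall. Then the splittings $\phi_t^{-1}S$ form a finite set, because there are only finitely many walls all of whose crossing lines meet a given ball of $T$.

\begin{definition}\label{linger}
A \textit{product splitting} is a free splitting with at least two orbits of vertices with nontrivial stabilizer. A ray $(\phi_t)$ \textit{lingers in product regions} if there is a finite set $\mathcal S$ of product splittings with the following property: for each $n$ there is a splitting $S$ such that $\phi_t^{-1}S\in\mathcal S$ for $n$ consecutive values of $t$.
\end{definition}

The set of $\phi$ with $\phi^{-1}S=S_0$ is empty or a left coset of the stabilizer of $S_0$, so this agrees with the description in the introduction.

\section{Main Theorem}\label{main}

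We first show that an ending lamination is connected in a strong sense, and that it can be nearly disconnected only along a product splitting. We then show that two diverging rays with the same lamination produce this situation in a limit. The last subsection constructs the non-rigid examples.

\textbf{Notation:} $\gamma$ is a hyperbolic ray and $\Lambda=\Lambda(\gamma)$. Given $L\geq 1$, a \textit{window} in $T_t$ is a segment of length $2L$ of a leaf. The graph $\Gamma_L(t)$ has the windows as vertices, two being adjacent if their union is a segment of length $2L+1$ of a leaf. This is an equivariant form of the Rauzy graph of symbolic dynamics. A line is \textit{spliced at time $n$} if in $T_n$ it is covered by two leaves and one edge.

\subsection{Connectivity}

\begin{lemma}\label{conn}
The graph $\Gamma_L(t)$ is connected. The distance in it between two translates of a window with adjacent centers is bounded in terms of $L$ and $N$ only.
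\end{lemma}

\begin{proof}
After a shift we may take $t=0$. There are finitely many orbits of segments of length $2L+1$ in $T_0$. So by Lemma \ref{closure} there is $n$ such that, for every line spliced at time $n$, each of its segments of length $2L+1$ in $T_0$ lies in a leaf. Such a line traces a path in $\Gamma_L(0)$.

Suppose that two leaves are at distance at most one in $T_n$. A line joining an end of the first to a different end of the second is spliced at time $n$, and its path meets the paths of both leaves. Since every vertex of $T_n$ lies on a leaf, $\Gamma_L(0)$ is connected. The bound is uniform because the graph is determined by a set of words of length $2L+1$, and there are finitely many such sets.
\end{proof}

\begin{lemma}\label{cross}
Let $U$ be a side of a wall. There is $D$, depending only on $U$, $T_0$ and the constants of $\gamma$, such that every line $m$ crossing $U$ stays within distance $D$, in all the trees $T_t$, of some fixed leaf crossing $U$. In particular every wall is crossed by a leaf.
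\end{lemma}

\begin{proof}
Fix $n$. Let $g_i$, $i\in\mathbb Z$, be the consecutive vertices of $m$ in $T_n$, and choose a leaf $\ell_i$ through $g_i$. As $i\to\pm\infty$, at least one end of $\ell_i$ approaches the corresponding end of $m$. So either some $\ell_i$ crosses $U$, or there is $i$ such that $\ell_i$ and $\ell_{i+1}$ have their ends on opposite sides. In the second case, some line from an end of $\ell_i$ to an end of $\ell_{i+1}$ contains the edge $[g_i,g_{i+1}]$. In both cases we obtain a line $m_n$ which crosses $U$, is spliced at time $n$ and meets $m$ in $T_n$.

The distance between $m_n$ and $m$ is the distance between the sections $x=p^{m_n}p^m1$ and $p^mx$. It vanishes at time $n$, and at time $0$ it is bounded in terms of $U$. By \eqref{convex} it is at most some $D$ on $[0,n]$. A subsequence of the $m_n$ converges to a line crossing $U$. This line is a leaf by Lemma \ref{closure}, and it is within $D$ of $m$ at all times.
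\end{proof}

\subsection{Splittings from colorings}

\begin{definition}
A \textit{coloring} of $\Lambda$ is an $\F$-invariant assignment of $0$ or $1$ to the windows in $T_0$, for some $L$. A \textit{switch} consists of a leaf and an edge of it such that the windows of the leaf centered at the two endpoints of the edge have different colors. The coloring is \textit{admissible} if there are finitely many orbits of switches and, for each color, some leaf has all its windows of that color.
\end{definition}

\begin{prop}\label{split}
If $\Lambda$ has an admissible coloring, then there is a product splitting $S$ such that $\{\phi_t^{-1}S: t\geq 0\}$ is finite.
\end{prop}

\begin{proof}
Leaves have trivial stabilizer, so each leaf has finitely many switches. Each end of a leaf thus has an eventual color, which does not depend on the leaf. Call a leaf or a class \textit{mixed} if it has ends of both colors. There are finitely many orbits of mixed classes. Every mixed leaf is isolated in $\Lambda$: it has a switch at some edge, nearby leaves have a switch at the same edge, and only finitely many leaves do.

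\textbf{Step 1: each mixed class $P$ gives a wall whose crossing leaves are exactly the mixed leaves of $P$.}
Write $P=P_0\sqcup P_1$ according to color. Since $P$ is finite and its mixed leaves are isolated, there are disjoint clopen sets $V_i\supset P_i$ such that the only leaves between $V_0$ and $V_1$ are those between $P_0$ and $P_1$. Define $\chi(\xi,\eta)\in\mathbb Z/2$ to be $1$ exactly when one of $\xi,\eta$ is in $V_0$ and the other in $V_1$. The identity
\begin{equation}\label{cocycle}
\chi(\xi,\eta)+\chi(\eta,\zeta)+\chi(\zeta,\xi)=0
\end{equation}
is a clopen condition on triples, and it holds when all three points lie in one class. Let $E_g$ be the set of ends of the leaves through the vertex $g$ of $T_n$. If $g,g'$ are adjacent in $T_n$, any line with ends in $E_g\cup E_{g'}$ is spliced at time $n$. By Lemma \ref{closure} and compactness, we can fix $n$ so large that \eqref{cocycle} holds on all these sets $E_g\cup E_{g'}$.

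Choose $\zeta_g\in E_g$ such that the geodesic from $1$ to $\zeta_g$ in $T_n$ passes through $g$. Since $T_n$ is a tree, there is $h:\F\to\mathbb Z/2$ with $h(g)+h(g')=\chi(\zeta_g,\zeta_{g'})$ for adjacent $g,g'$. The right side vanishes when $g$ is far from $1$, since then $\zeta_g$ and $\zeta_{g'}$ are close. So $h$ extends continuously to $\partial\F$.

Let $\{\xi,\eta\}$ be a leaf. By \eqref{cocycle}, $h(g)+\chi(\zeta_g,\xi)$ is constant as $g$ runs along it, and letting $g\to\xi$ shows that the constant is $h(\xi)$. The same holds for $\eta$. Adding the two, we get $h(\xi)+h(\eta)=\chi(\xi,\eta)$. The level sets of $h$ on $\partial\F$ form the required wall. It is unique: the sum of two such functions $h$ takes equal values at the ends of every leaf, so it is constant by Lemma \ref{cross}. Hence the family of these walls is $\F$-invariant.

\textbf{Step 2: the walls are nested.}
Let $P\neq P'$ be mixed classes. No leaf of $P'$ crosses the wall of $P$, so this wall has a side $U$ disjoint from $P'$. Likewise the wall of $P'$ has a side $U'$ disjoint from $P$. A leaf crossing $U\cap U'$ would cross $U$ or $U'$, and so would have its ends in $P\cup P'$. But $U\cap U'$ misses $P\cup P'$. By Lemma \ref{cross}, $U\cap U'$ is empty. Let $S$ be the splitting defined by the walls, or a point if there is no mixed class.

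\textbf{Step 3: $S$ is a product splitting.}
Fix a blow-up $Y$ of $S$ and an equivariant quasi-isometry $T_0\to Y$. A leaf crosses one edge of $S$ if it is mixed and none otherwise. So each end $\xi$ of a leaf is an end of the vertex space of some vertex $v(\xi)$. Fix a vertex $v_*$ of $S$. The number
$$\operatorname{color}(\xi)+d_S(v_*,v(\xi))\pmod 2$$
is the same at the two ends of a leaf. Call it the parity of the leaf.

Only finitely many orbits of leaves have switches. So there is $B$ such that every leaf, after deleting a segment of length at most $B$, consists of two half-lines, each of which has constant color and maps into the $B$-neighborhood of the vertex space of its end. The $B$-neighborhoods of distinct vertex spaces meet in sets of uniformly bounded diameter. Hence two leaves with a long enough common segment have the same parity. By Lemma \ref{conn}, applied with a large $L$, all leaves have the same parity.

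For $i=0,1$, a leaf of constant color $i$ lies in the vertex space of some vertex $v_i$. This space is infinite, so $v_i$ has nontrivial stabilizer. Comparing parities shows that every translate of $v_0$ is at odd distance from $v_1$. So $v_0$ and $v_1$ lie in different orbits.

\textbf{Step 4: the set $\{\phi_t^{-1}S\}$ is finite.}
Let $m$ be any line crossing the wall of $P$. By Lemma \ref{cross} it stays within $D$ of a mixed leaf $\ell$ of $P$, and therefore within $D$ of the section $p^\ell p^m1$. At time $0$ the distance between this section and $p^\ell1$ is bounded independently of $m$. By \eqref{contract} it remains so.

If two leaves $\ell,\ell'$ share an end, then $p^\ell p^{\ell'}1$ lies on both, so by \eqref{contract} the sections $p^\ell1$ and $p^{\ell'}1$ stay a bounded distance apart. This therefore holds for any two of the finitely many leaves of $P$. So in each $T_t$ all lines crossing the wall meet one ball, of radius independent of $t$. The claim follows from Section \ref{sec:walls}.
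\end{proof}

\subsection{Comparing two rays}
In this subsection $\gamma'$ is a second hyperbolic ray with lamination $\Lambda$. Objects attached to it carry a prime, and $K,C,\lambda,M$ are chosen to work for both rays. The first lemma also holds with the two rays exchanged.

\begin{lemma}\label{transfer}
The following hold for all sufficiently large $t$, all $s$, all leaves $\ell$ and all $a,b\in\F$.
\begin{enumerate}
\item If $d^\ell_t(a,b)\geq M$ and $d'^\ell_s(a,b)\geq M$, then the projections of $a$ and $b$ to $\ell$ lie in the same order in $T_t$ and in $T'_s$.
\item Suppose that a line $m$ contains the $M$-neighborhood of $[p^\ell_ta,p^\ell_tb]$ in $\ell\subset T_t$. Then every vertex of $[p'^\ell_sa,p'^\ell_sb]$ at distance at least $M$ from both its endpoints is interior to $\ell\cap m$ in $T'_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity of $\F$ is a quasi-isometry from $T_0$ to $T'_0$. In (1), by Lemma \ref{order}(1), the projections are at least $\lambda^t$ apart in $T_0$. So for large $t$ their order is the same in $T_t$, $T_0$ and $T'_0$. By the same lemma it is the same in $T'_0$ and $T'_s$.

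In (2), Lemma \ref{order}(2) puts $p^\ell_0a$ at depth at least $\lambda^t$ in $\ell\cap m$. So for large $t$ the point $p'^\ell_0a$ is interior to $\ell\cap m$ in $T'_0$, and the sections $p'^\ell a$ and $p'^\ell p'^ma$ agree at time $0$. By Lemma \ref{order}(1) they are less than $M$ apart at time $s$. The same holds for $b$. Thus both endpoints of the segment are at distance less than $M$ from the projection of $m$ to $\ell$, and (2) follows.
\end{proof}

The next lemma says that lengths along leaves determine the tree.

\begin{lemma}\label{close}
For each $B\geq 1$ there is $D$, depending only on $B$, $M$ and $N$, with the following property. Let $t$ be large, and suppose that
$$B^{-1}\leq\frac{d'^\ell_s(a,b)+1}{d^\ell_t(a,b)+1}\leq B$$
for all leaves $\ell$ and all $a,b\in\F$. Then $d(\phi_t,\phi'_s)\leq D$.
\end{lemma}

\begin{proof}
Choose $L\geq M+B(M+1)$. Let $\sigma$ be a window in $T_t$ with center $g$, and let $\ell,m$ be leaves containing it. Let $a,b\in\sigma$ be the two vertices at distance $L-M$ from $g$. In $T'_s$ their projections to $\ell$ are at least $M$ away from $p'^\ell_sg$, and they lie on opposite sides of it by Lemma \ref{transfer}(1). By Lemma \ref{transfer}(2) the point $p'^\ell_sg$ is interior to $\ell\cap m$, so it equals $p'^m_sg$.

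Thus $\sigma\mapsto p'^\ell_sg$ is a well defined equivariant $2B$-Lipschitz map from the vertices of $\Gamma_L(t)$ to $T'_s$. By Lemma \ref{conn}, the basis of $T_t$ moves the image of a window centered at $1$ a bounded distance. This leaves finitely many possibilities for $\phi_s'^{-1}\phi_t$.
\end{proof}

When the rays separate, we look for a pair of times at which some leaf segments have collapsed for $\gamma'$ while others have not.

\begin{lemma}\label{times}
If $\gamma$ and $\gamma'$ are at infinite Hausdorff distance, there are $t_k,s_k\to\infty$ with the following properties, in which $\ell$ denotes a leaf and $a,b\in\F$.
\begin{enumerate}
\item If $d^\ell_{t_k}(a,b)\leq M$, then $d'^\ell_{s_k}(a,b)\leq M$.
\item For each $k$ there are $\ell,a,b$ with $d^\ell_{t_k}(a,b)\geq k$ and $d'^\ell_{s_k}(a,b)\leq M$.
\item For each $W$ there is $R$ such that, for all large $k$, there are $\ell,a,b$ with $d^\ell_{t_k}(a,b)\leq R$ and $d'^\ell_{s_k}(a,b)\geq W$.
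\end{enumerate}
\end{lemma}

\begin{proof}
With implications required for all $\ell,a,b$, put
\begin{align*}
s^+(t)&=\min\{s:\ d^\ell_t(a,b)\leq M\Rightarrow d'^\ell_s(a,b)\leq M\},\\
s^-(t)&=\max\{s:\ d^\ell_t(a,b)\geq M\Rightarrow d'^\ell_s(a,b)\geq M\}.
\end{align*}
The first set is nonempty and the second is bounded, by \eqref{lip} and \eqref{contract}. By Lemma \ref{order}(1) the second is nonempty for large $t$, and $s^\pm(t)\to\infty$. We consider only large $t$. Cutting a leaf in $T_t$ into pieces of length $M$, and using Lemma \ref{transfer}(1) for the second inequality, we get
\begin{equation}\label{compare}
d'^\ell_{s^+(t)}\leq d^\ell_t+M,\qquad d'^\ell_{s^-(t)}\geq d^\ell_t-M .
\end{equation}
If $d^\ell_{t+j}(a,b)\leq M$, then $d^\ell_t(a,b)\leq K^j(M+1)$. By \eqref{compare} and \eqref{contract} there is therefore $A$ with
\begin{equation}\label{up}
s^+(t+j)\leq s^+(t)+A(j+1)\qquad(j\geq0).
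\end{equation}
If $d^\ell_{t+j}(a,b)\geq M$, then $d^\ell_t(a,b)\geq\lambda^j$. By \eqref{compare} and \eqref{lip} there are therefore $\epsilon>0$ and $j_0$ with
\begin{equation}\label{down}
s^-(t+j)\geq s^-(t)+2\epsilon j\qquad(j\geq j_0).
\end{equation}

Suppose that $\Delta=s^+-s^-$ is bounded above. For $s=s^-(t)$ we can bound $d'^\ell_s+1$ by a uniform multiple of $d'^\ell_{s^+(t)}+1$, using \eqref{lip} if $s\leq s^+(t)$ and \eqref{contract} otherwise. By \eqref{compare} and Lemma \ref{close}, $\gamma$ then lies in a bounded neighborhood of $\gamma'$. Since both are quasigeodesic rays, they are at finite Hausdorff distance. So $\Delta$ is not bounded above.

Given $J\geq j_0$, we can thus choose $u$, as large as we like, with $\Delta(u)>A(J+1)$ and $\Delta(u)\geq\Delta(u-J)$. By \eqref{down}, $s^+(u)-s^+(u-J)\geq2\epsilon J$. Let $t$ minimize $s^+(r)-\epsilon r$ over $r\in[u-J,u]$, and put $j=u-t$ and $s=s^+(t)$. Then
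\begin{equation}\label{grow}
s^+(t+i)\geq s+\epsilon i\qquad(0\leq i\leq j).
\end{equation}
Also $s^+(u)-s\geq\epsilon J$, so $j\to\infty$ as $J\to\infty$, by \eqref{up}. Take $(t_k,s_k)=(t,s)$ for a rapidly increasing sequence of values of $J$.

Property (1) holds by definition. By \eqref{up}, $s\geq s^+(u)-A(J+1)>s^-(u)$. So there are $\ell,a,b$ with $d^\ell_u(a,b)\geq M$ and $d'^\ell_s(a,b)<M$. They have $d^\ell_t(a,b)\geq\lambda^j$, which gives (2). Finally let $1/\epsilon\leq i\leq j$. There are $\ell,a,b$ with $d^\ell_{t+i}(a,b)\leq M$ and $d'^\ell_{r}(a,b)>M$ for $r=s^+(t+i)-1$. They have $d^\ell_t(a,b)\leq K^i(M+1)$, and $d'^\ell_s(a,b)\geq\lambda^{\epsilon i-1}$ by \eqref{grow}. This gives (3).
\end{proof}

\begin{prop}\label{color}
If $\gamma$ and $\gamma'$ are at infinite Hausdorff distance, then the lamination of some limit ray of $\gamma$ has an admissible coloring.
\end{prop}

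\begin{proof}
Take $t_k,s_k$ from Lemma \ref{times}. At stage $k$ we apply $\Phi_{t_k}^{-1}$ to both rays. Then $T_{t_k}$ becomes $T$ and $\Lambda$ becomes a lamination $\Lambda_k$. We write $T'$ for the image of $T'_{s_k}$.

\textbf{Step 1: weights.}
For a segment $\sigma\subset T$ of a leaf $\ell\in\Lambda_k$, let $w^\ell(\sigma)$ be the distance in $T'$ between the projections of its endpoints to $\ell$. Segments of length at most $M$ have $w^\ell\leq M$. Together with Lemma \ref{transfer}(1), this shows that the corresponding signed distance is always at least $-M$. So $w^\ell$ is additive under concatenation of two segments, up to an error of $4M$. If another leaf $m$ contains $\sigma$, then trimming $M$ from each end of $\sigma$ and applying Lemma \ref{transfer}(2) gives $w^m(\sigma)\geq w^\ell(\sigma)-6M$.

Define the \textit{weight} $w_k(\sigma)$ to be the maximum of $w^\ell(\sigma)$ over the leaves containing $\sigma$, and let $c=20M$. Weights are $\F$-invariant, and
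\begin{equation}\label{weight}
0\leq w_k(\sigma)\leq|\sigma|+M,\qquad |w_k(\sigma\sigma')-w_k(\sigma)-w_k(\sigma')|\leq c .
\end{equation}
In particular, adding an edge changes the weight by at most $2c$, and passing to a subsegment increases it by at most $2c$. Call a segment \textit{heavy} if its weight is at least $3c$. A segment containing $n$ non-overlapping heavy segments has weight at least $cn$.

Pass to a subsequence so that the shifts of $\gamma$ by $t_k$ converge to a limit ray $\gamma_\infty$. We also arrange that each segment of $T$ either lies in no leaf of $\Lambda_k$ for all large $k$, or lies in one for all large $k$ and has an eventually constant weight $w(\sigma)$. Let $\Lambda_\infty$ be the set of lines all of whose segments are of the second kind. These are the limits of leaves of the $\Lambda_k$, so $\Lambda_\infty\subset\Lambda(\gamma_\infty)$ by Lemma \ref{closure}. The function $w$ satisfies \eqref{weight}.

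By Lemma \ref{times}(2) there are segments of length tending to infinity with $w_k\leq c$. So some line of $\Lambda_\infty$ has all its segments of weight at most $3c$. By Lemma \ref{times}(3), $w$ is unbounded.

\textbf{Step 2: counting.}
We claim that for each $W$ there are finitely many lines $\ell_1,\dots,\ell_n\in\Lambda_\infty$ through $1$ such that every segment of $\Lambda_\infty$ with weight in $[c,W]$ has a translate which lies in some $\ell_i$ and comes within $M$ of $1$. It is enough to prove this for each $\Lambda_k$, with $n$ independent of $k$, and then take limits of the lines.

Consider the leaf segments of radius $W+3M$ centered at $1$ in $T'$. Their number is bounded independently of $k$. For each of them choose one leaf containing it, and mark the projection of $1$ to this leaf in $T$.

Let $\sigma=[a,b]\subset T$ have weight in $[c,W]$, attained on a leaf $\ell$. Translate so that in $T'$ the vertex $1$ lies on $\ell$ between the projections of $a$ and $b$, at distance at least $M$ from both. By Lemma \ref{transfer}(1), the projection $o$ of $1$ to $\ell$ in $T$ is within $M$ of $\sigma$. Let $m$ be the chosen leaf which agrees with $\ell$ within distance $W+3M$ of $1$ in $T'$. The two vertices of $\ell\subset T$ at distance $2M$ from $\sigma$ have projections within $W+2M$ of $1$ in $T'$. Apply Lemma \ref{transfer}(2) to them, with the rays exchanged. It shows that in $T$ every vertex of $\ell$ within $M$ of $\sigma$ is interior to $\ell\cap m$. So $\sigma\subset m$, and $o$ is the marked point of $m$. Translating the marked points to $1$ proves the claim.

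Each half of each $\ell_i$ either has no heavy segment beyond some point, or has infinitely many disjoint heavy segments. In the second case a segment of weight at most $W$ that comes within $M$ of $1$ extends only a bounded distance along that half. We now fix $W=20c$ and conclude that there is $D$ with the following property.
\begin{itemize}
\item[($*$)] If a segment of $\Lambda_\infty$ has weight at most $20c$ and contains a heavy segment, then it has a translate in some $\ell_i$ all of whose heavy subsegments come within $D$ of $1$.
\end{itemize}

\textbf{Step 3: coloring $\Lambda_\infty$.}
Take $L>D$. Give a window of $\Lambda_\infty$ color $1$ if its weight is at least $4c$, and color $0$ otherwise. Then we have:
\begin{itemize}
\item[($**$)] If a window $\beta$ of a line in $\Lambda_\infty$ has weight at most $8c$, then one of the two half-lines adjacent to $\beta$ has no heavy initial segment.
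\end{itemize}
Otherwise the shortest heavy initial segments $\alpha$ and $\omega$ have weight at most $5c$, so that $w(\alpha\beta\omega)\leq20c$. By ($*$) the distance $2L$ between $\alpha$ and $\omega$ is at most $2D$, a contradiction.

At a switch, the window $\beta$ of color $1$ has weight in $[4c,8c]$, so it is heavy. A line with infinitely many switches would have such a window with three disjoint heavy segments on each side of it, contradicting ($**$). So each line of $\Lambda_\infty$ has finitely many switches.

Consider a line with a switch, and extend its window $\beta$ along the half-line given by ($**$). The resulting segments have weight at most $12c$, so ($*$) applies to all of them. Only finitely many elements of $\F$ move $\beta$ to within $D$ of $1$. So one translation and one $\ell_i$ work for arbitrarily long extensions, and our line shares an end with a translate of $\ell_i$. Classes of $\Lambda(\gamma_\infty)$ are finite, so only finitely many orbits of lines of $\Lambda_\infty$ have switches.

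By Step 1 some line of $\Lambda_\infty$ has constant color $0$. To find one of color $1$, take a segment of very large weight, and delete its shortest initial and terminal segments of weight at least $4c$. The remainder has large weight, so it is long. Every window in it is adjacent to heavy segments on both sides, so it has color $1$ by ($**$). A limit of translates of these remainders is a line of constant color $1$.

\textbf{Step 4: coloring $\Lambda(\gamma_\infty)$.}
Let $\xi$ be an end of a leaf $m\in\Lambda(\gamma_\infty)$ and let $P$ be its class. Choose a clopen set $U$ with $U\cap P=\{\xi\}$. By Lemma \ref{cross} there are leaves of $\Lambda_k$ which cross $U$ and stay uniformly close to $m$ along the shifted rays. A limit of them is a line $\ell\in\Lambda_\infty$ which crosses $U$ and stays close to $m$ along $\gamma_\infty$. By Lemma \ref{closure} the ends of $\ell$ lie in $P$, so one of them is $\xi$.

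Thus every end of a leaf of $\Lambda(\gamma_\infty)$ is an end of a line of $\Lambda_\infty$, and every leaf whose class has two points belongs to $\Lambda_\infty$. By Lemma \ref{finite} only finitely many orbits of leaves lie outside $\Lambda_\infty$. Give color $0$ to all windows not yet colored. Each of these remaining leaves has finitely many switches, because it shares each of its ends with a line of $\Lambda_\infty$. So the coloring is admissible.
\end{proof}

\subsection{Shearing}
A \textit{split pair} $(\theta,S)$ for $\gamma$ consists of a two-sided limit $\theta=(\theta_t)_{t\in\mathbb Z}$ of $\gamma$ and a product splitting $S$ such that $\{\theta_t^{-1}S\}$ is finite. If $\gamma$ lingers, we get a split pair by taking a limit centered at the midpoints of the intervals in Definition \ref{linger}.

Given a split pair, choose a blow-up of each of the finitely many splittings $\theta_t^{-1}S$ and transport it by $\theta_t$. This gives blow-ups $Y_t$ of $S$, uniformly equivariantly quasi-isometric to the trees $\theta_tT$. The pair $(\theta_t^{-1}S,\theta_t^{-1}\theta_{t+1})$ takes finitely many values. Hence corresponding vertex spaces of $Y_t$ and $Y_{t+1}$ are related by uniform equivariant quasi-isometries, which match the attaching points of each edge of $S$ up to bounded error.

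A \textit{gap function} is the function $f(t)$ giving the distance in $Y_t$ between the attaching points of two distinct edges of $S$ at a vertex with nontrivial stabilizer. Attaching points define $\kappa'$-sections for a uniform $\kappa'$. So gap functions satisfy \eqref{convex} with uniform constants.

\begin{lemma}\label{gap}
Let $(\theta,S)$ be a split pair for $\gamma$.
\begin{enumerate}
\item The nontrivial vertex stabilizers of $S$ have rank at least three.
\item Reduced paths in $S$ whose interior vertices have trivial stabilizer have bounded length.
\item Suppose that $S$ has the largest number of edge orbits among all split pairs for $\gamma$. Then for each $D$ there is $n$ such that every gap function satisfies $f(r)+f(s)\geq D(f(t)+1)$ whenever $r\leq t-n$ and $s\geq t+n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{qg} no nontrivial element has bounded translation length in all the $Y_t$. A generator of a stabilizer of rank one would have length one in every $Y_t$. For a stabilizer of rank two the commutator of a basis would have length four, since by Nielsen's theorem it is independent of the basis up to conjugacy and inversion. This proves (1). If a path as in (2) contains an oriented edge and its translate by $g\neq1$, then the axis of $g$ in $S$ meets only vertices with trivial stabilizer. So $g$ has the same length in every $Y_t$. This proves (2).

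Suppose that (3) fails for some $D$ and all $n$. For large $n$, inequality \eqref{convex} first bounds $f(t)$, and then bounds $f$ on all of $[t-n,t+n]$, independently of $n$. Shift by $t$ and pass to a limit. There are finitely many choices for $\theta_t^{-1}S$, and finitely many orbits of pairs of nearby edges in its chosen blow-up. So we obtain a split pair with the same number of edge orbits, which we again call $(\theta,S)$, and edges $e\neq e'$ at a vertex $v$ whose gap function is bounded on $\mathbb Z$.

An element of the stabilizer of $v$ taking $e$ to $e'$ would have bounded length in all $Y_t$, so there is none. We can therefore, equivariantly, detach $e$ and $e'$ from $v$, attach both to a new vertex, and join this vertex to $v$ by a new edge. The result is a product splitting $S^+$ with one more orbit of edges. Perform the same operation on $Y_t$, attaching the new edge where $e$ was attached. Since the gap is bounded, we get blow-ups of $S^+$ which are uniformly equivariantly quasi-isometric to the $Y_t$. By Section \ref{sec:walls}, $(\theta,S^+)$ is a split pair. This contradicts maximality.
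\end{proof}

\begin{prop}\label{shear}
If $\gamma$ lingers in product regions, then there are continuum many hyperbolic rays with lamination $\Lambda$ that are pairwise at infinite Hausdorff distance.
\end{prop}

\begin{proof}
Take $(\theta,S)$ as in Lemma \ref{gap}(3), and vertices $v_0,v_1$ in different orbits with nontrivial stabilizers. Let $Y_{r,t}$ be the blow-up of $S$ which takes its vertex spaces and attaching points from $Y_r$ over the orbit of $v_0$, and from $Y_t$ elsewhere. Its quotient has boundedly many edges. So it is uniformly equivariantly quasi-isometric to $\theta_{r,t}T$ for some $\theta_{r,t}\in\out$, and we take $\theta_{t,t}=\theta_t$. The quasi-isometries between vertex spaces fit together, so changing $r$ or $t$ by one moves $\theta_{r,t}$ a bounded distance. Put
$$h_k(t)=t+\big\lfloor\tfrac12\max(0,k-|t|)\big\rfloor,\qquad \theta^k_t=\theta_{h_k(t),t}.$$
The paths $\theta^k$ have uniformly bounded steps, and $\theta^k_t=\theta_t$ for $|t|\geq k$.

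We check that they flare uniformly. Let $\tau(t)$ be the translation length of $g\neq 1$ in $Y_{h_k(t),t}$. If $g$ fixes a vertex of $S$, this is its length in $Y_t$ or in $Y_{h_k(t)}$. Otherwise
$$\tau(t)=e+\sum_{i=1}^qf_i(u_i(t)),$$
where $e$ is the translation length of $g$ in $S$, each $f_i$ is a gap function, and each $u_i$ is $h_k$ or the identity. By Lemma \ref{gap}(2), $e$ is at most a fixed multiple of $q$. Also $h_k(t+n)-h_k(t)\geq n/2-1$. Apply Lemma \ref{flare}(3) in the first case, and Lemma \ref{gap}(3) to each term in the second. We find that for each $D$,
$$\tau(t-n)+\tau(t+n)\geq D\,\tau(t)$$
for all $n$ above a bound independent of $g$, $t$ and $k$. Hence one value of $n$ satisfies Lemma \ref{flare}(4) for $\gamma$ and for all the $\theta^k$.

For $k>2n$ choose pairwise disjoint intervals $[r_k-2k,r_k+2k]$ on which $\gamma$ is a left translate of $\theta|_{[-2k,2k]}$. Given a set $I$ of integers greater than $2n$, form $\gamma_I$ by replacing this subpath, for each $k\in I$, with the same translate of $\theta^k|_{[-2k,2k]}$. Every subpath of $\gamma_I$ of length $2n$ lies in $\gamma$ or in a translate of some $\theta^k$, so $\gamma_I$ is hyperbolic. It agrees with $\gamma$ at infinitely many times. For boundary points $a,b$ the number $d^\ell_t(a,b)$ does not depend on the choice of lifts, so parts (2) and (4) of Lemma \ref{leaf} give $\Lambda(\gamma_I)=\Lambda$.

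Let $k\in I\setminus I'$. There are elements $g_0,g_1$, fixing $v_0,v_1$ respectively, of translation length one in $Y_{h_k(0),0}$. Both have uniformly bounded length at time $r_k$ along $\gamma_I$. Along $\gamma_{I'}$ they have uniformly bounded length at the times $r_k+\lfloor k/2\rfloor$ and $r_k$ respectively. By Lemma \ref{qg}, the distance from $\gamma_I(r_k)$ to $\gamma_{I'}$ tends to infinity with $k$. So $\gamma_I$ and $\gamma_{I'}$ are at infinite Hausdorff distance whenever $I$ and $I'$ have infinite symmetric difference.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{ELT}
A hyperbolic ray $\gamma$ in $\out$ is rigid if and only if it does not linger in product regions. If it lingers, then there are continuum many hyperbolic rays with ending lamination $\Lambda(\gamma)$ no two of which have equivariantly quasi-isometric bundles.
\end{thm}

\begin{proof}
Suppose that $\gamma$ is not rigid. By Lemma \ref{qg} some hyperbolic ray with the same lamination is at infinite Hausdorff distance from it. By Propositions \ref{color} and \ref{split} there are a limit ray $(\theta_t)$ of $\gamma$ and a product splitting $S$ such that $\mathcal S=\{\theta_t^{-1}S\}$ is finite. Every initial segment of $(\theta_t)$ is a left translate of a subpath of $\gamma$, so $\gamma$ lingers. The converse and the last sentence follow from Proposition \ref{shear} and Lemma \ref{qg}.
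\end{proof}

\section{Applications}\label{appl}

We first apply Theorem \ref{ELT} to individual rays. We then turn to non-elementary groups, where the branching of geodesics removes the freedom to shear.

\subsection{The dependence on the rank}
Recall that $\phi\in\out$ has a hyperbolic mapping torus if and only if it has no nontrivial periodic conjugacy class \citep{BF-92,Br-00}. Such automorphisms are called hyperbolic, and they exist in every rank at least three.

\begin{thm}\label{rank}
Every hyperbolic ray in $\out$ is rigid if and only if $N\leq5$.
\end{thm}

\begin{proof}
A hyperbolic ray that is not rigid has a split pair, by Theorem \ref{ELT}. Then $N\geq6$ by Lemma \ref{gap}(1). Conversely let $N\geq6$. Write $\F=A*B$ with both ranks at least three, and choose hyperbolic automorphisms $\Phi_A,\Phi_B$ of the factors. Normal forms in $A*B$ show that $\Phi_A*\Phi_B$ has no nontrivial periodic conjugacy class. Its powers form a hyperbolic ray which fixes a product splitting, and so is not rigid.
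\end{proof}

\begin{cor}
Let $N\geq3$ be arbitrary.
\begin{enumerate}
\item For hyperbolic $\phi\in\out$, the ray $(\phi^t)$ is rigid if and only if no positive power of $\phi$ fixes a product splitting.
\item A hyperbolic ray whose orbit in the free splitting graph is a quasigeodesic is rigid.
\end{enumerate}
\end{cor}

\begin{proof}
If $\phi^{-t}S\in\mathcal S$ for more than $|\mathcal S|$ values of $t$, then $S$ is periodic under $\phi$. This gives (1). For (2), the subpaths in Definition \ref{linger} have orbits of uniformly bounded diameter in the free splitting graph.
\end{proof}

\begin{remark}\label{examples}
The rays generated by $\Phi_A*\Phi_B$ and $\Phi_A^2*\Phi_B$ have the same lamination. To see this, take a basis adapted to $A*B$. The length of $[a,b]\cap\ell$ in $(\Phi_A^r*\Phi_B^t)T$ is then the sum of a nonnegative function of $r$ and one of $t$, and Lemma \ref{leaf} applies. The same holds for the inverses, so Theorem \ref{groups} below fails for cyclic groups.

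Non-rigidity also occurs in irreducible groups. Let $\cH$ be freely generated by high powers of $\Phi_A*\Phi_B$ and of a fully irreducible hyperbolic automorphism. Then $G_\cH$ is hyperbolic by \cite{Uy-19}. Almost every geodesic ray in $\cH$, for the hitting measure of simple random walk, contains arbitrarily high powers of the first generator and so is not rigid. By \cite{MT-18}, almost every such ray converges to the boundary of the free factor graph.
\end{remark}

\subsection{Rigidity of non-elementary extensions}
Let $\cH<\out$ be such that $G_\cH$ is hyperbolic. Then $\cH$ is hyperbolic \citep{Mo-96}, and we assume that it is non-elementary. We use three known facts. All geodesics in a Cayley graph of $\cH$ satisfy \eqref{convex} with the same constants \citep[Proposition 5.8]{MS-12}. The lamination of a geodesic ray converging to $z\in\partial\cH$ is Mitra's lamination $\Lambda_z$ \citep[Theorem C]{Fi-20}. The pairs identified by $\partial\F\to\partial G_\cH$ are the lines of $\Lambda_\cH=\bigcup_z\Lambda_z$ \citep{Mj-97}.

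\begin{lemma}\label{overlap}
For $\cH$ as above, the following hold.
\begin{enumerate}
\item Let $z\neq y$ in $\partial\cH$, and let $\phi$ lie on a geodesic between them. Then any $\ell\in\Lambda_z$ and $m\in\Lambda_y$ overlap in $\phi T$ in length at most $C$.
\item If a hyperbolic ray $\gamma$ has $\Lambda(\gamma)\subset\Lambda_\cH$, then $\Lambda(\gamma)$ lies in a single $\Lambda_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a,b\in\F$, the length of $[a,b]\cap\ell\cap m$ is the distance between the sections $p^\ell p^ma$ and $p^\ell p^mb$ over the geodesic. It is bounded toward both ends by Lemma \ref{leaf}, so it is at most $C$ by \eqref{convex}. This proves (1). In particular, in any fixed tree the overlaps between leaves of $\Lambda_z$ and $\Lambda_y$ are bounded in terms of $z$ and $y$.

Let $n$ be the number of segments of radius $M$ centered at a vertex of $T$. Suppose that $\Lambda(\gamma)$ meets $n+1$ of the sets $\Lambda_z$. For each $t$, two of these sets contain leaves of $\Lambda(\gamma)$ that share a segment of radius $M$ in $T_t$. By Lemma \ref{order}(2) these leaves overlap in $T_0$ in length at least $\lambda^t$, which is impossible for large $t$. So $\Lambda(\gamma)$ meets finitely many $\Lambda_z$. Now apply Lemma \ref{conn} with $L$ greater than all the overlaps between them.
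\end{proof}

\begin{prop}\label{coset}
Let $\cH,\cH'$ be non-elementary with hyperbolic extensions. There is $D$ such that, whenever $\psi\in\out$ satisfies $\psi\Lambda_{\cH'}=\Lambda_\cH$, all but finitely many elements of $\cH$ lie within $D$ of $\psi\cH'$.
\end{prop}

\begin{proof}
In this proof ``uniform'' means depending only on $\cH$ and $\cH'$. We regard $\psi\cH'$ as a translate of the Cayley graph of $\cH'$. Apply Lemma \ref{overlap} to both groups. It gives a bijection $z\mapsto z'$ from $\partial\cH$ to the boundary of $\psi\cH'$ such that the geodesic rays to $z'$ have lamination $\Lambda_z$.

Let $\phi\in\cH$ be far from $1$. Since $\cH$ is non-elementary, $\phi$ is uniformly close to a center of a triangle with vertices $1,z,y$, for some distinct $z,y\in\partial\cH$. Let $\gamma$ be a geodesic ray from $1$ to $z$, and choose $t$ with $\phi_t$ uniformly close to $\phi$. Let $\gamma'$ be a geodesic ray from $\psi$ to $z'$, and choose $s$ with $\phi'_s$ uniformly close to a center of $\psi,z',y'$. We use the same lifts of $1$ and $\psi$ for all $\phi$. By Lemma \ref{overlap}(1), overlaps between leaves of $\Lambda_z$ and $\Lambda_y$ are uniformly bounded in both $T_t$ and $T'_s$.

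\textbf{Claim:} If $\ell\in\Lambda_z$ and $d^\ell_t(a,b)\leq M$, then in $T_0$ the segment $[p^\ell_0a,p^\ell_0b]$ is covered by a uniformly bounded number of leaves of $\Lambda_y$.

\textit{Proof of claim:} Follow $\gamma$ up to time $t$, and then a geodesic ray from $1$ to $y$. This path is uniformly close to a geodesic ray, so it is a hyperbolic ray with uniform constants and lamination $\Lambda_y$. We take $M$ to work for all such rays. Let $a^+,b^+$ be the endpoints of the $M$-neighborhood of $[p^\ell_ta,p^\ell_tb]$ in $\ell\subset T_t$. Apply Lemma \ref{conn} to the new ray with $L=M$. It gives a path of windows $\sigma_0,\dots,\sigma_n$ of $\Lambda_y$ in $T_t$, of uniformly bounded length, whose centers $g_i$ run from $a^+$ to $b^+$.

Let $m_i\in\Lambda_y$ contain $\sigma_{i-1}\cup\sigma_i$. By Lemma \ref{order}(2), $g_i$ has the same projection to $m_i$ and to $m_{i+1}$ in $T_0$. So $m_1\cup\dots\cup m_n$ is connected in $T_0$. The sections $p^\ell p^{m_1}a^+$ and $p^\ell p^{m_n}b^+$ pass through $a^+$ and $b^+$ at time $t$. By Lemma \ref{order}(1) they lie on opposite sides of $[p^\ell_0a,p^\ell_0b]$ at time $0$. Hence the connected set contains this segment, and the claim is proved.

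Taking $d^\ell_t(a,b)=M$, we see that some leaves of $\Lambda_z$ and $\Lambda_y$ overlap in $T_0$ in length at least a uniform multiple of $\lambda^t$. Their overlap in $T'_s$ is bounded, so $s\to\infty$ as $\phi\to\infty$.

Let $[u,v]\subset\ell\cap m$ in $T_0$, where $m\in\Lambda_y$. The sections $p'^\ell u$ and $p'^\ell p'^mu$ start at a distance bounded in terms of $\psi$. By \eqref{contract} they are within $M$ at time $s$, once $s$ is large. The same is true for $v$. Hence $d'^\ell_s(u,v)$ exceeds the overlap of $\ell$ and $m$ in $T'_s$ by at most $2M$, and is uniformly bounded. In the same way $d'^\ell_s(a,p^\ell_0a)\leq M$ for large $s$, and likewise for $b$.

By the claim, $d^\ell_t(a,b)\leq M$ now implies a uniform bound on $d'^\ell_s(a,b)$. Subdividing, we get $d'^\ell_s+1\leq B(d^\ell_t+1)$ with $B$ uniform. The reverse inequality follows by exchanging the two rays. By Lemma \ref{close}, $d(\phi_t,\phi'_s)$ is uniformly bounded.
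\end{proof}

\begin{thm}\label{groups}
Let $\cH,\cH'<\out$ be non-elementary subgroups with hyperbolic extensions. The following are equivalent:
\begin{enumerate}
\item $\Lambda_\cH=\Lambda_{\cH'}$.
\item There is an $\F$-equivariant homeomorphism $\partial G_\cH\to\partial G_{\cH'}$.
\item $\cH\cap\cH'$ has finite index in $\cH$ and in $\cH'$.
\end{enumerate}
Moreover $\cH$ has finite index in the stabilizer of $\Lambda_\cH$ in $\out$.
\end{thm}

\begin{proof}
If (3) holds, the two extensions have a common subgroup of finite index containing $\F$, which gives (2). A homeomorphism as in (2) preserves the attracting fixed point of each nontrivial element of $\F$. These points are dense in $\partial\F$, so it carries one Cannon--Thurston map to the other, which gives (1). If (1) holds, Proposition \ref{coset} with $\psi=1$ shows that each group is covered by finitely many cosets of the other. This is (3).

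The group $\cH$ preserves $\Lambda_\cH$. By Proposition \ref{coset} with $\cH'=\cH$, the stabilizer is a finite union of double cosets $\cH\psi\cH$. For each such $\psi$ the group $\psi\cH\psi^{-1}$ has ending lamination set $\Lambda_\cH$, so it is commensurable with $\cH$. Each of these double cosets is therefore a finite union of cosets of $\cH$.
\end{proof}

Theorem \ref{ELT} decides which rays are rigid, but it does not list all the rays that share the lamination of a non-rigid one. This leaves a question: must two hyperbolic rays with the same ending lamination fellow travel away from product regions, and differ inside them only by time changes in the vertex groups?

\end{document}
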